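\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[Stokes and Lam\'e systems with interfaces]{Null controllability for the Stokes system with discontinuous viscosity and stabilization of elastic composites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Stokes and Lam\'e systems in a bounded domain made of several phases, with coefficients that jump across $C^{1,\alpha}$ interfaces. Carleman estimates across an interface are known for scalar equations, but their proofs do not apply to these two systems, whose characteristics are multiple. We show that smallness nevertheless propagates through the interfaces with a H\"older modulus, whatever the size and the sign of the jumps. We deduce that the multiphase Stokes system is null controllable from any open set and in any time $T$, at a cost $C\e^{C/T}$, and that the energy of an elastic composite with a local Kelvin--Voigt damping decays logarithmically. The proof is carried out in the frequency domain. Its main point is a Carleman estimate for the transmission system, obtained from two one-sided estimates and a compactness argument in a thin layer around the interface.
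\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Flows of immiscible fluids and vibrations of composite bodies are described by equations whose coefficients jump across interfaces. To control or to damp such a system from a small region, one has to carry information through these interfaces, and the usual tool is a Carleman estimate. For one scalar equation the question is well understood. Null controllability of the heat equation was obtained in \cite{DOP} under a monotonicity condition on the jump, and this condition was removed in \cite{LRR1,LRR2}. Transmission problems for waves were treated in \cite{Be2}, anisotropic and Lipschitz coefficients in \cite{LRL,DFLVW,CW}, and scalar operators of higher order in \cite{BLR}; see also \cite{EIMO} for a recent multiplier approach to waves and plates. In \cite{AHR}, Ammari, Hassine and Robbiano proved logarithmic decay for the wave equation with a discontinuous Kelvin--Voigt damping, by viewing the resolvent equation as a transmission problem and applying a Carleman estimate to it.

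For the systems of continuum mechanics, the corresponding results concern a single phase. Unique continuation and three-ball inequalities for the Stokes system are proved in \cite{FL,LUW}, and null controllability in \cite{Im,FGIP}. Chaves-Silva and Lebeau \cite{CL} obtained the cost $C\e^{C/T}$ for a constant viscosity in a smooth domain. For the Lam\'e system we refer to \cite{AM,EINT} for quantitative unique continuation and to \cite{Be1} for logarithmic decay. A common device is to pass to the curl and the divergence of the solution, which satisfy Laplace equations up to lower order terms. At an interface these quantities obey no closed transmission conditions, and the scalar theory cannot be applied to them. Qualitative unique continuation survives, since vanishing Cauchy data are transmitted. But solving a Cauchy problem from the interface only gives a logarithmic modulus, which is too weak for null controllability. To our knowledge, null controllability of the Stokes system with a discontinuous viscosity and an arbitrary control region has remained open, as has H\"older propagation of smallness across an interface for the Stokes and Lam\'e systems in arbitrary dimension. We settle these questions here.

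Let $n\geq2$ and $0<\alpha<1$. Let $\Omega\subset\R^n$ be a bounded connected open set with $C^{1,\alpha}$ boundary, and let $\Gamma\subset\Omega$ be a compact $C^{1,\alpha}$ hypersurface without boundary, not necessarily connected. The components of $\Omega\setminus\Gamma$ are called the phases. We are given real functions $\rho$, $\nu$, $\lambda$ whose restrictions to each phase extend to $C^2$ functions on $\R^n$, and which satisfy
\begin{equation}\label{pos}
\rho\geq c,\qquad \nu\geq c,\qquad n\lambda+2\nu\geq c
\end{equation}
for some $c>0$. We set
$$
\varepsilon(u)=\tfrac12\big(\nabla u+(\nabla u)^{t}\big),\qquad \T(u)=2\nu\,\varepsilon(u)+\lambda(\dv u)I .
$$
Finally, $\omega$ is any nonempty open subset of $\Omega$.

Consider the controlled Stokes system
\begin{equation}\label{stokes}
\left\{\begin{array}{ll}
\rho\,\partial_tu-\dv(2\nu\,\varepsilon(u))+\nabla p=\rho\,\mathbf 1_\omega f,\quad \dv u=0&\text{in }(\Omega\setminus\Gamma)\times(0,T),\\
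{[u]}=0,\quad [2\nu\,\varepsilon(u)-pI]\,\mathbf n=0&\text{on }\Gamma\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u^0&\text{in }\Omega,
\end{array}\right.
\end{equation}
where $[\,\cdot\,]$ is the jump across $\Gamma$ and $\mathbf n$ is a unit normal. Let $\cH$ be the closure in $L^2(\Omega)^n$ of the divergence free fields of $H_0^1(\Omega)^n$.

\begin{thm}\label{thm-control}
There exists $C>0$ such that for every $T>0$ and every $u^0\in\cH$ one can find $f\in L^2(\omega\times(0,T))^n$ with
$$
\|f\|_{L^2(\omega\times(0,T))}\leq C\e^{C/T}\|u^0\|_{L^2(\Omega)}
$$
for which the solution of \eqref{stokes} satisfies $u(\cdot,T)=0$.
\end{thm}

The control may thus act in any one of the phases, and its cost has the same order as in \cite{CL}.

Next, let $a\in L^\infty(\Omega)$ satisfy $a\geq0$ in $\Omega$ and $a\geq a_0>0$ in $\omega$. Consider the damped elastic composite
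\begin{equation}\label{lame}
\left\{\begin{array}{ll}
\rho\,\partial_t^2u-\dv\big(\T(u)+a\,\varepsilon(\partial_tu)\big)=0&\text{in }\Omega\times(0,+\infty),\\
u=0&\text{on }\partial\Omega\times(0,+\infty),\\
(u,\partial_tu)(\cdot,0)=(u^0,u^1)&\text{in }\Omega,
\end{array}\right.
\end{equation}
understood in the weak sense, so that displacement and total traction are continuous across $\Gamma$. Its energy is
$$
E(u,t)=\frac12\int_\Omega\big(\rho|\partial_tu|^2+\T(u):\varepsilon(u)\big)\dd x .
$$

\begin{thm}\label{thm-decay}
Let $\cA$ be the generator of \eqref{lame}, defined in Section~\ref{sec-wp}. For each integer $k\geq1$ there is $C>0$ such that
$$
E(u,t)\leq\frac{C}{(\log(2+t))^{2k}}\|(u^0,u^1)\|^2_{\mathcal D(\cA^k)},\qquad t\geq0,\quad (u^0,u^1)\in\mathcal D(\cA^k).
$$
\end{thm}

Both theorems follow from one stationary estimate. For an open set $O\subset\Omega$, we write $\cL u=f$ in $O$ if $u\in H^1(O)^n$ and
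\begin{equation}\label{weak}
\int_O\T(u):\varepsilon(v)\dd x=\int_O\rho\,f\cdot v\dd x\qquad\text{for all }v\in H_0^1(O)^n .
\end{equation}
This is the \emph{Lam\'e case}. In the \emph{Stokes case} we take $\lambda=0$ and require both $u$ and $v$ to be divergence free. We allow the frequency to be an operator. Let $H$ be a real separable Hilbert space and $Z$ a bounded operator on $H$. For $U\in H^1(O;H^n)$, the equation $\cL U=ZU$ means that $\cL\langle U,h\rangle=\langle ZU,h\rangle$ for every $h\in H$. We put
$$
\kappa(Z)=1+\|Z\|^{1/2}+\|Z^*Z-ZZ^*\|^{1/3},
$$
and we write $\|\cdot\|_O$ for the norm of $L^2(O)$.

\begin{thm}\label{thm-interp}
In both cases, for every compact set $\mathcal K\subset\Omega$ there exist $C>0$ and $\theta\in(0,1)$, independent of $H$ and $Z$, such that all solutions of $\cL U=ZU$ in $\Omega$ satisfy
\begin{equation}\label{interp}
\|U\|_{\mathcal K}\leq\e^{C\kappa(Z)}\|U\|_\omega^{\theta}\,\|U\|_\Omega^{1-\theta}.
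\end{equation}
If in addition $U=0$ on $\partial\Omega$, then
\begin{equation}\label{global}
\|U\|_\Omega\leq\e^{C\kappa(Z)}\|U\|_\omega .
\end{equation}
\end{thm}

For $H=\R$ and $Z=\mu^2$, \eqref{interp} is a three-ball inequality across the interfaces with constant $\e^{C(1+|\mu|)}$. Our results do not cover anisotropic elasticity, interfaces meeting each other or the boundary, or surface tension.

We take from \cite{AHR} the plan of working at fixed frequency on the transmission system, with a Carleman weight that is steeper on the side where the solution is known. Such weights go back to \cite{Be2,LRR1,LRL}, where the traces on the interface are estimated by microlocal analysis. We estimate no trace. On each side we control the solution by its mass in a layer whose thickness is the inverse of the Carleman parameter. To avoid any loss in this step, we make the weight more convex near the interface, in the spirit of \cite{KT}. The mass in the layer is then absorbed by compactness, and only qualitative unique continuation for a flat interface is needed. To pass to the evolution problem, we replace the extra variable of Lebeau and Robbiano \cite{LR} by a weighted shift $Z$ that is almost normal.

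Section~\ref{sec-wp} contains the functional framework and the local elliptic estimates. Section~\ref{carleman} is devoted to the Carleman estimate and to Theorem~\ref{thm-interp}. Theorems~\ref{thm-control} and~\ref{thm-decay} are proved in Section~\ref{sec-control}.

\section{Well-posedness and local regularity}\label{sec-wp}

Let $\cV$ be $H_0^1(\Omega)^n$ in the Lam\'e case, and its divergence free subspace in the Stokes case. Let $\cH$ be the closure of $\cV$ in $L^2(\Omega,\rho\dd x)^n$, with norm $\|\cdot\|_\cH$, and identify $\cH$ with its dual. By \eqref{pos} and Korn's inequality, the left-hand side of \eqref{weak} is a coercive symmetric form on $\cV$, which we take as scalar product. It defines an isomorphism $L:\cV\to\cV'$, and a positive self-adjoint operator with compact resolvent on $\cH$, also denoted by $L$. System \eqref{stokes} reads
$$
u'+Lu=P(\mathbf 1_\omega f),
$$
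where $P$ is the orthogonal projection onto $\cH$. It has a unique solution in $C([0,T];\cH)\cap L^2(0,T;\cV)$.

For \eqref{lame} we complexify the spaces and define $\cB:\cV\to\cV'$ by $\langle\cB u,v\rangle=\int_\Omega a\,\varepsilon(u):\overline{\varepsilon(v)}\dd x$. On $\cV\times\cH$ we set
$$
\cA(u,v)=(v,-Lu-\cB v),\qquad\mathcal D(\cA)=\{(u,v)\in\cV\times\cV:\ Lu+\cB v\in\cH\}.
$$
This operator is dissipative, since $\operatorname{Re}\langle\cA(u,v),(u,v)\rangle=-\langle\cB v,v\rangle$. It has the bounded inverse $(f,g)\mapsto(-L^{-1}(g+\cB f),f)$. By the Lumer--Phillips theorem it generates a semigroup of contractions.

We turn to local estimates. We write $B_R$ for the ball of radius $R$ centered at $0$. The following Caccioppoli inequality is classical \cite{GM}; we recall why it is insensitive to jumps.

\begin{lem}\label{lem-cacc}
Let $G=B_{2R}$, or $G=B_{2R}\cap\{x_n>g(x')\}$ with $g(0)=0$ and $|\nabla g|\leq\frac1{10}$. Let the coefficients be bounded, measurable and satisfy \eqref{pos}. Assume that $\cL u=f$ in $G$ and, in the second case, that $u=0$ on the graph of $g$. Then
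$$
\|\nabla u\|_{G\cap B_{3R/2}}\leq C(\|u\|_G+\|f\|_G),
$$
where $C$ depends only on $n$, $R$ and the bounds on the coefficients.
\end{lem}

\begin{proof}
Let $3R/2\leq s<t\leq2R$, and let $\eta\in C_0^\infty(B_t)$ be equal to $1$ on $B_s$, with $0\leq\eta\leq1$ and $|\nabla\eta|\leq2/(t-s)$. The set $G\cap B_t$ is star-shaped with respect to the ball $B(Re_n,R/4)$. In the Stokes case, Bogovskii's theorem \cite[Chapter III]{Ga} therefore gives $w\in H_0^1(G\cap B_t)^n$ with
$$
\dv w=\dv(\eta^2u)=2\eta\nabla\eta\cdot u,\qquad\|w\|_{H^1}\leq C(t-s)^{-1}\|u\|_G .
$$
In the Lam\'e case let $w=0$. Testing \eqref{weak} with $\eta^2u-w$ and applying Korn's inequality to $\eta u$, we get
$$
\|\nabla u\|^2_{G\cap B_s}\leq\tfrac12\|\nabla u\|^2_{G\cap B_t}+C(t-s)^{-2}(\|u\|_G^2+\|f\|_G^2).
$$
The usual iteration on the radii gives the result.
\end{proof}

Inside a phase the coefficients are $C^2$, and interior regularity applies \cite{GM,Ga}. If $\cL u=f$ in a ball $B(x,2s)$ contained in a phase, then
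\begin{equation}\label{inner}
s\|\nabla u\|_{B(x,s)}+s^2\|\nabla^2u\|_{B(x,s)}\leq C\big(\|u\|_{B(x,2s)}+s^2\|f\|_{B(x,2s)}\big),
\end{equation}
and $u\in H^3_{\rm loc}$ if $f\in H^1_{\rm loc}$. Inequalities of this kind extend to $H$-valued functions with the same constants, by summation over an orthonormal basis.

The next lemma is the familiar reduction to the curl and the divergence; see for instance \cite{EINT}.

\begin{lem}\label{lem-red}
Let $\cL U=ZU$ in an open subset of a phase. Let $q$ be the collection of the functions $w_{jk}=\partial_jU_k-\partial_kU_j$ and $\vartheta=\dv U$. Then $|\Delta U|\leq C|\nabla q|$, and every component $q_i$ of $q$ satisfies
$$
|\Delta q_i+b_iZq_i|\leq C\big(|\nabla q|+|\nabla U|+\|Z\|\,|U|\big),
$$
where $b_i=\rho/\nu$ for $w_{jk}$ and $b_i=\rho/(2\nu+\lambda)$ for $\vartheta$.
\end{lem}

\begin{proof}
The first claim follows from $\Delta U_k=\partial_k\vartheta+\sum_j\partial_jw_{jk}$. The equation reads
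$$
\nu(\Delta U+\nabla\vartheta)+2\varepsilon(U)\nabla\nu+\nabla\pi=-\rho ZU,
$$
where $\pi=\lambda\vartheta$ in the Lam\'e case and $-\pi$ is the pressure in the Stokes case. We take its curl and, in the Lam\'e case, its divergence; in the Stokes case $\vartheta=0$. By the identities
$$
2(\partial_j\varepsilon_{kl}-\partial_k\varepsilon_{jl})=\partial_lw_{jk},\qquad2\sum_k\partial_k\varepsilon_{kl}=\Delta U_l+\partial_l\vartheta,
$$
the second derivatives of $U$ that occur are all combinations of first derivatives of $q$. The leading terms are $\nu\Delta w_{jk}$ and $(2\nu+\lambda)\Delta\vartheta$, and $2\nu+\lambda\geq\nu$ by \eqref{pos}.
\end{proof}

\section{Carleman estimate}\label{carleman}

We work near a point of a hypersurface $\Sigma$, and take this point as the origin. There are three situations.
\begin{enumerate}
\item[(i)] $\Sigma$ is a piece of $\Gamma$.
\item[(ii)] $\Sigma$ is a piece of a sphere contained in a phase.
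\item[(iii)] $\Sigma$ is a piece of $\partial\Omega$. In this case solutions are required to vanish on $\Sigma$, and are extended by zero.
\end{enumerate}
After a rotation, $\Sigma$ is the graph $x_n=g(x')$ with $g(0)=0$ and $\nabla g(0)=0$. Let $d$ be the Whitney extension \cite[Chapter VI]{St} of the first order jet of $x_n-g(x')$ on $\Sigma$. It is $C^{1,\alpha}$, smooth outside $\Sigma$, and in a small ball around $0$ it vanishes exactly on $\Sigma$ and satisfies
\begin{equation}\label{dist}
|\nabla d-e_n|\leq\tfrac1{10},\qquad|\nabla^kd|\leq C|d|^{1+\alpha-k}\quad(k=2,3,4).
\end{equation}
We set $O_\pm=\{\pm d>0\}$. In (i) and (ii) either side may be chosen as $O_+$. In (iii), $O_+$ is the side of $\Omega$.

Let $\Lambda\geq3$ be a large constant, to be fixed. Let $r\leq1/40$ be any radius so small that $B_{2r}$ lies in the above ball, meets $\Gamma\cup\partial\Omega$ only along $\Sigma$, and that $\Lambda|d|^\alpha\leq\alpha/8$ in $B_{2r}$. We define
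\begin{equation}\label{phi}
\phi=d+\frac{\Lambda}{\alpha(1+\alpha)}|d|^{1+\alpha},\qquad\text{so that}\quad|\phi-d|\leq\frac{|d|}8\quad\text{in }B_{2r}.
\end{equation}

We first consider one side $O=O_\pm$, on which we write $y=|d|$. For parameters $\sigma\geq\tau\geq1$ we set
$$
G=\{x\in O\cap B_{2r}:\ \sigma y>8\Lambda\},\qquad m=(y^{-2}+\sigma y^{\alpha-1})^{1/2},
$$
$$
\psi=\sigma\phi-\Lambda\log(\sigma y)-\tau|x|^2 .
$$
Thus $\psi=h(y)-\tau|x|^2$, where $h''=\Lambda m^2$ and $|h'\mp\sigma|\leq\sigma/8$ in $G$. If $\sigma$ is large, depending on $\Lambda$, then \eqref{dist} gives the following bounds in $G$, with constants independent of $\Lambda$:
\begin{gather}
\sigma\leq m^2,\qquad y^{-1}\leq m\leq\sigma/\Lambda,\qquad|\nabla^km|\leq Cm^{k+1}\quad(k=1,2),\label{w1}\\
|\nabla\psi|\leq2\sigma,\qquad|\nabla\psi\cdot\nabla y|\geq\sigma/2,\label{w2}\\
|\nabla^2\psi-\Lambda m^2\,\nabla y\otimes\nabla y|\leq Cm^2,\qquad|\Delta^2\psi|\leq C\Lambda m^2y^{-2}\leq C\sigma^2m^2 .\label{w3}
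\end{gather}
For \eqref{w3}, note that $|h'\nabla^ky|\leq C\sigma y^{1+\alpha-k}\leq Cm^2y^{2-k}$ and $|h^{(k)}|\leq C\Lambda m^2y^{2-k}$ for $k=2,3,4$.

\begin{lem}\label{lem-scalar}
Let $b$ be a real Lipschitz function. There is $C>0$ such that, for $\Lambda$ large, $\sigma\geq\sigma_0(\Lambda)$ and $\kappa(Z)\leq\sigma$, every $H$-valued $v\in H^2$ with compact support in $G$ satisfies
\begin{align}
\Lambda^{1/2}\big\|m\e^\psi(\sigma|v|+|\nabla v|)\big\|_G&\leq C\|\e^\psi(\Delta+bZ)v\|_G,\label{c1}\\
\Lambda^{1/2}\big\|m^2\e^\psi(\sigma|v|+|\nabla v|)\big\|_G&\leq C\|m\e^\psi\Delta v\|_G .\label{c2}
\end{align}
The constant $C$ does not depend on $\Lambda$, $\sigma$, $\tau$, $H$ or $Z$.
\end{lem}

\begin{proof}
Norms and scalar products are taken in $L^2(G;H)$. Let $w=\e^\psi v$, and let $Z_s$ and $Z_a$ be the symmetric and antisymmetric parts of $Z$. Then $\e^\psi(\Delta+bZ)v=Sw+Aw$, where
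$$
S=S_0+bZ_s,\quad S_0=\Delta+|\nabla\psi|^2,\qquad A=A_0+bZ_a,\quad A_0=-2\nabla\psi\cdot\nabla-\Delta\psi .
$$
Integration by parts gives
\begin{align*}
2(S_0w,A_0w)&=\int4\nabla^2\psi(\nabla w,\nabla w)+\big(4\nabla^2\psi(\nabla\psi,\nabla\psi)-\Delta^2\psi\big)|w|^2,\\
2(S_0w,bZ_aw)&=-2\int\langle\nabla b\cdot\nabla w,Z_aw\rangle,\\
2(bZ_sw,A_0w)&=2\int(\nabla\psi\cdot\nabla b)\langle Z_sw,w\rangle,\\
2(bZ_sw,bZ_aw)&=\frac12\int b^2\langle(Z^*Z-ZZ^*)w,w\rangle .
\end{align*}
Since $\kappa(Z)\leq\sigma$, the last three terms are bounded by $C(\sigma\|\nabla w\|^2+\sigma^3\|w\|^2)$. Using \eqref{w1}--\eqref{w3}, we obtain
\begin{equation}\label{c3}
\|Sw+Aw\|^2\geq\|Sw\|^2+(\Lambda-C)\sigma^2\|mw\|^2-C\|m\nabla w\|^2 .
\end{equation}
On the other hand, computing $(Sw,m^2w)$ and using $m\leq\sigma/\Lambda$, we find
\begin{equation}\label{c4}
\|m\nabla w\|^2\leq\|Sw\|\,\|m^2w\|+C\sigma^2\|mw\|^2\leq\Lambda^{-2}\|Sw\|^2+C\sigma^2\|mw\|^2 .
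\end{equation}
For $\Lambda$ large, \eqref{c3} and \eqref{c4} yield
$$
\|Sw+Aw\|^2\geq\tfrac12\|Sw\|^2+\tfrac\Lambda2\sigma^2\|mw\|^2\geq C^{-1}\Lambda\big(\sigma^2\|mw\|^2+\|m\nabla w\|^2\big).
$$
This gives \eqref{c1}, because $|\nabla\psi|\leq2\sigma$.

Now apply \eqref{c1} to $mv$ with $Z=0$. By \eqref{w1},
$$
|\Delta(mv)-m\Delta v|\leq Cm^2(\sigma|v|+|\nabla v|),\qquad|\nabla(mv)-m\nabla v|\leq C\sigma m|v| .
$$
The commutator is absorbed for $\Lambda$ large, and \eqref{c2} follows.
\end{proof}

We can now estimate a solution of the system on one side by its mass in a thin layer. We denote by $\cC$ the shell $B_{2r}\setminus B_r$.

\begin{prop}\label{prop-side}
One can fix $\Lambda$ so that, with $N=\Lambda+2$ and $R_0=11\Lambda$, the following holds for some $C,\tau_0>0$. If $\sigma\geq\tau\geq\max(\tau_0,\kappa(Z))$ and $\cL U=ZU$ in $O\cap B_{2r}$, then
\begin{multline}\label{side}
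\big\|(1+\sigma|d|)^{-N}\e^{\sigma\phi-\tau|x|^2}U\big\|_{O\cap B_r}\\
\leq C\big\|\e^{-\tau|x|^2}U\big\|_{O\cap B_r\cap\{|d|<R_0/\sigma\}}+C\big\|\e^{\sigma\phi-\tau|x|^2}U\big\|_{O\cap\cC}.
\end{multline}
\end{prop}

It is essential that $C$ depends neither on $\tau$ nor on the ratio $\sigma/\tau$.

\begin{proof}
Let $\eta=\chi(x)\chi_1(\sigma y)$. Here $\chi\in C_0^\infty(B_{3r/2})$ equals $1$ on $B_{5r/4}$, and $\chi_1$ is smooth, vanishes on $(-\infty,9\Lambda]$ and equals $1$ on $[10\Lambda,+\infty)$. For $\sigma$ large we have $|\nabla^k\eta|\leq C\sigma^k$, $k=1,2$. The balls of radius $2/\sigma$ centered on the support of $\nabla\eta$ lie in
$$
G'=G\cap\big(\{\sigma y<R_0\}\cup\cC\big),
$$
and the oscillation of $\psi$ on each of them is at most $8$. We apply \eqref{inner} with $s=1/\sigma$ on a family of such balls with bounded overlap. Since $\|Z\|\leq\sigma^2$, we get
\begin{equation}\label{err}
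\big\|\e^\psi(\sigma^3|U|+\sigma^2|\nabla U|+\sigma|\nabla^2U|)\big\|_{\operatorname{supp}\nabla\eta}\leq C\mathcal E,\qquad\mathcal E=\sigma^3\|\e^\psi U\|_{G'} .
\end{equation}
With $q$ as in Lemma~\ref{lem-red}, set
$$
X=\big\|m\e^\psi(\sigma|\eta q|+|\nabla(\eta q)|)\big\|_G,\qquad Y=\big\|m^2\e^\psi(\sigma|\eta U|+|\nabla(\eta U)|)\big\|_G .
$$
We apply \eqref{c1} to the components of $\eta q$, and \eqref{c2} to those of $\eta U$. All terms containing a derivative of $\eta$ are bounded by \eqref{err}, as $m\leq\sigma$. By Lemma~\ref{lem-red} and $m^2\geq\sigma$,
\begin{align*}
\Lambda^{1/2}X&\leq C\big\|\e^\psi(|\nabla(\eta q)|+|\nabla(\eta U)|+\sigma^2|\eta U|)\big\|_G+C\mathcal E\leq C(X+Y+\mathcal E),\\
\Lambda^{1/2}Y&\leq C\|m\e^\psi\nabla(\eta q)\|_G+C\mathcal E\leq C(X+\mathcal E).
\end{align*}
The constants in front of $X$ and $Y$ do not depend on $\Lambda$. We fix $\Lambda$ large and obtain $Y\leq C\mathcal E$. Since $m\geq y^{-1}$, this implies
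$$
\big\|(\sigma y)^{-2}\e^\psi U\big\|_{O\cap B_r\cap\{\sigma y>10\Lambda\}}\leq C\|\e^\psi U\|_{G'} .
$$
Recall that $\e^\psi=(\sigma y)^{-\Lambda}\e^{\sigma\phi-\tau|x|^2}$, and that $\sigma\phi$ is bounded where $\sigma y<R_0$. Hence $\|\e^\psi U\|_{G'}$ is bounded by the right-hand side of \eqref{side}. The same is true of the part of the left-hand side of \eqref{side} where $\sigma y\leq10\Lambda$, and the proof is complete.
\end{proof}

The transmission conditions enter only through the next lemma.

\begin{lem}\label{lem-block}
Let $R\geq2$ and $\delta>0$. There exist $C_\delta,s_\delta>0$ such that, if $z\in\Sigma\cap\overline{B}_{3r/2}$, $0<s\leq s_\delta$ and $\cL u=f$ in $\Omega\cap B(z,2Rs)$, then
$$
\|u\|_{B(z,Rs)}\leq\delta\|u\|_{B(z,2Rs)}+C_\delta\big(\|u\|_{B(z,2Rs)\cap\{d>s\}}+s^2\|f\|_{B(z,2Rs)}\big).
$$
\end{lem}

\begin{proof}
Otherwise the inequality fails with $C_\delta=k$ for some $z_k$, $s_k\leq1/k$, $u_k$ and $f_k$. We translate $z_k$ to $0$, rotate so that the tangent plane to $\Sigma$ becomes $\{x_n=0\}$, and dilate by $1/s_k$. The form of the system is unchanged. Keeping the same names for the rescaled functions, we normalize $\|u_k\|_{B_{2R}}=1$. Then $\|u_k\|_{B_R}>\delta$ and $\|f_k\|_{B_{2R}}\to0$. By \eqref{dist} we also have $\|u_k\|_{B_{2R}\cap\{x_n>2\}}\to0$.

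The rescaled surfaces converge to $\{x_n=0\}$ in $C^1$. Along a subsequence, the coefficients converge almost everywhere to functions that are constant on each half-ball. By Lemma~\ref{lem-cacc} we may assume that $u_k\to u$ weakly in $H^1(B_{3R/2})$ and strongly in $L^2(B_{3R/2})$. Thus $u\neq0$, and $u=0$ on the nonempty set $B_{3R/2}\cap\{x_n>2\}$.

In the upper half-ball $u$ solves a homogeneous Stokes or Lam\'e system with constant coefficients. It is therefore biharmonic, hence analytic, and it vanishes in this half-ball. In situation (iii), $u$ also vanishes in the lower half-ball. In situations (i) and (ii), $u$ satisfies \eqref{weak} in the whole ball with the limit coefficients and $f=0$. Since $u=0$ in the upper half-ball, this identity remains true if the coefficients are given their lower values everywhere. So $u$ is analytic in the ball. In all situations $u=0$, which is a contradiction.
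\end{proof}

For $K\geq1$ we introduce the continuous weight
$$
\varphi=K\phi-|x|^2\quad\text{where }d\geq0,\qquad\qquad\varphi=\phi-|x|^2\quad\text{where }d\leq0 .
$$
Our Carleman estimate is stated directly for solutions, the usual cut-off terms being placed on the right-hand side.

\begin{thm}\label{thm-carl}
There exist $K$, $C$ and $C_0$, independent of $H$ and $Z$, such that every solution of $\cL U=ZU$ in $\Omega\cap B_{2r}$ satisfies
\begin{equation}\label{carl}
\|\e^{\tau\varphi}U\|_{B_r}\leq C\tau^N\|\e^{\tau\varphi}U\|_{\cC}\qquad\text{for all }\tau\geq C_0\kappa(Z).
\end{equation}
\end{thm}

\begin{proof}
Until $K$ is chosen, all constants are independent of it. Let $\tau\geq\max(\tau_0,\kappa(Z))$ and set
$$
F=\e^{-\tau|x|^2}U,\qquad M=\|F\|_{B_r\cap\{|d|<R_0/\tau\}},\qquad\mathcal R=\|\e^{\tau\varphi}U\|_\cC .
$$
We use Proposition~\ref{prop-side} with $\sigma=K\tau$ in $O_+$ and with $\sigma=\tau$ in $O_-$. In situation (iii) there is nothing to estimate in $O_-$. As $\sigma\geq\tau$ on both sides, we get
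\begin{equation}\label{two}
\big\|(1+\sigma|d|)^{-N}\e^{\sigma\phi}F\big\|_{B_r}+\|\e^{\sigma\phi}F\|_\cC\leq C(M+\mathcal R).
\end{equation}
It remains to bound $M$ by $\mathcal R$.

Let $R=3R_0$. By \eqref{phi}, the function $(1+\sigma|d|)^{-N}\e^{\sigma\phi}$ is at least $C^{-1}\e^{K\tau d/2}$ in $O_+$, and at least $C^{-1}$ in $O_-\cap\{|d|<3R/\tau\}$. Hence \eqref{two} gives
\begin{equation}\label{WW}
\begin{split}
W&:=\|F\|_{B_{2r}\cap\{|d|<3R/\tau\}}\leq C(M+\mathcal R),\\
W'&:=\|F\|_{B_{2r}\cap\{d>1/\tau\}}\leq C\e^{-K/2}(M+\mathcal R).
\end{split}
\end{equation}

Take a maximal $R_0/\tau$-separated family $(z_j)$ in $\Sigma\cap\overline{B}_{3r/2}$. For $\tau$ large, the balls $B(z_j,R/\tau)$ cover $B_r\cap\{|d|<R_0/\tau\}$. The doubled balls have bounded overlap and lie in $B_{2r}\cap\{|d|<3R/\tau\}$, and the oscillation of $\tau|x|^2$ on each of them is at most $R$. We apply Lemma~\ref{lem-block} with $s=1/\tau$ to the components of $U$, multiply by $\e^{-\tau|z_j|^2}$, square and sum. For $\tau\geq1/s_\delta$ this yields
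$$
M\leq C\delta W+CC_\delta\big(W'+\tau^{-2}\|Z\|\,W\big).
$$
Together with \eqref{WW},
$$
M\leq C\big(\delta+C_\delta\e^{-K/2}+C_\delta\tau^{-2}\|Z\|\big)(M+\mathcal R).
$$
We choose first $\delta$ small, then $K$ large, and then $C_0$ large, so that the factor in front of $M+\mathcal R$ is at most $1/2$ for $\tau\geq C_0\kappa(Z)$. Then $M\leq\mathcal R$, and \eqref{carl} follows from \eqref{two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-interp}]
We normalize $\|U\|_\Omega=1$ and write $\kappa=\kappa(Z)$. In the local setting above, let
$$
V=\{x\in B_r:\ \varphi>-r^2/4\},\qquad Q=\overline{B}_{2r}\cap\{d\geq r^2/(4K)\}.
$$
Then $V$ is a neighborhood of $0$ and $Q$ is a compact subset of $O_+$. On $\cC\setminus Q$ we have $\varphi\leq-r^2/2$. So \eqref{carl} gives $c_1,c_2>0$ such that
$$
\|U\|_V\leq C\big(\e^{c_1\tau}\|U\|_Q+\e^{-c_2\tau}\big),\qquad\tau\geq C_0\kappa .
$$
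Take $\tau=C_0\kappa+(c_1+c_2)^{-1}\log(1/\|U\|_Q)$, or let $\tau\to\infty$ if $\|U\|_Q=0$. We obtain
\begin{equation}\label{local}
\|U\|_V\leq\e^{C\kappa}\|U\|_Q^{c_2/(c_1+c_2)} .
\end{equation}

Let $\mathcal G$ be the set of points of $\Omega$ having a neighborhood on which \eqref{interp} holds, with some $C$ and $\theta$, for all $H$, $Z$ and $U$. It is open and contains $\omega$, and \eqref{interp} holds on each of its compact subsets. Since $r$ may be taken arbitrarily small, \eqref{local} shows that a point of $\Sigma$ belongs to $\mathcal G$ as soon as one side of $\Sigma$ near this point is contained in $\mathcal G$.

Suppose that a phase meets $\mathcal G$ without being contained in it. Then there is an open ball in $\mathcal G$ whose closure lies in that phase and whose boundary contains a point outside $\mathcal G$. This contradicts situation (ii). So each phase is contained in $\mathcal G$ or disjoint from it. If a point of $\Gamma$ lies in the closure of $\mathcal G$, one of the adjacent phases is therefore contained in $\mathcal G$, and the point belongs to $\mathcal G$ by situation (i). Hence $\mathcal G$ is closed in $\Omega$, and $\mathcal G=\Omega$. This proves \eqref{interp}.

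If $U=0$ on $\partial\Omega$, situation (iii) gives the same inequality near each boundary point. By compactness $1=\|U\|_\Omega\leq\e^{C\kappa}\|U\|_\omega^\theta$, which is \eqref{global}.
\end{proof}

\section{Controllability and stabilization results}\label{sec-control}

We denote by $\Pi_\tau$ the spectral projection of $L$ on $[0,\tau^2]$. The two remaining theorems rest on the following lemma, valid in both the Stokes and the Lam\'e case.

\begin{lem}\label{lem-low}
There is $C>0$ such that, for all $\tau\geq1$ and $u\in\Pi_\tau\cH$,
\begin{equation}\label{low}
\|u\|_\cH\leq\e^{C\tau}\Big(\int_0^{1/\tau}\|\e^{-tL}u\|_\omega^2\dd t\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $u$ is real. Let $H=\ell^2(\{0,1,2,\dots\})$ and
$$
\gamma_k=2\tau^{3/2}\min(k,\tau)^{1/2},\qquad(Z\xi)_k=\gamma_{k+1}\xi_{k+1}\qquad(k\geq0).
$$
Then $\|Z\|\leq2\tau^2$. The operator $ZZ^*-Z^*Z$ is diagonal, with entries $\gamma_{k+1}^2-\gamma_k^2\in[0,4\tau^3]$. Thus $\kappa(Z)\leq5\tau$. Define $U=(U^{(k)})_{k\geq0}$ by
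$$
U^{(0)}=u,\qquad U^{(k)}=\frac{L^ku}{\gamma_1\cdots\gamma_k}.
$$
Since $\tau^2/\gamma_j=\frac12\max(1,\tau/j)^{1/2}$ and $\tau^j/j!\leq\e^\tau$, we have
\begin{equation}\label{tail}
\|U^{(k)}\|_\cH\leq2^{-k}\e^{\tau/2}\|u\|_\cH .
\end{equation}
Also $\|U^{(k)}\|_\cV\leq\tau\|U^{(k)}\|_\cH$. So $U\in H_0^1(\Omega;H^n)$, and $\cL U=ZU$ by construction. By \eqref{global},
\begin{equation}\label{lad}
\|u\|_\cH\leq\e^{C_1\tau}\|U\|_\omega .
\end{equation}

To estimate $\|U\|_\omega$, consider the $L^2(\omega)^n$-valued function
$$
g(s)=(\e^{-sL/\tau}u)_{|\omega}=\sum_{k\geq0}g_ks^k,\qquad\|g_k\|_\omega\leq C\frac{\tau^k}{k!}\|u\|_\cH .
$$
Let $M\geq2\e$ and $J=\lceil M\tau\rceil$; the constants below do not depend on $M$. On $[0,1]$, the function $g$ differs from its Taylor polynomial of degree $J-1$ by at most $C(\e/M)^J\|u\|_\cH$. Expansion in Legendre polynomials shows that the coefficients of a polynomial of degree less than $J$ are at most $C^J$ times its norm in $L^2(0,1)$. Therefore
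$$
\|g_k\|_\omega\leq C^J\big(\|g\|_{L^2(0,1)}+(\e/M)^J\|u\|_\cH\big),\qquad k<J .
$$
Now $\|U^{(k)}\|_\omega=\|g_k\|_\omega\prod_{j=1}^k(j\tau/\gamma_j)$, and $j\tau/\gamma_j\leq M$ for $j\leq J/2$. We use this for $k\leq J/2$, and \eqref{tail} for $k>J/2$. It follows that
$$
\|U\|_\omega\leq JC^JM^{J/2}\|g\|_{L^2(0,1)}+\Big(J\big(C\e/\sqrt M\big)^J+C\e^{\tau/2}2^{-J/2}\Big)\|u\|_\cH .
$$
We fix $M$ so large that the last bracket is at most $\frac12\e^{-C_1\tau}$ for all $\tau\geq1$. Inserting this bound in \eqref{lad} and changing variables $t=s/\tau$, we obtain \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-control}]
We follow the telescoping argument of Miller \cite{Mi}. Let $u\in\cH$ and $0<t\leq1$, and put $\tau=M/t$ with $M\geq2$, so that $1/\tau\leq t/2$. We apply Lemma~\ref{lem-low} to $\Pi_\tau\e^{-tL/2}u$, and use
$$
\|(I-\Pi_\tau)\e^{-sL}u\|_\cH\leq\e^{-\tau^2t/2}\|u\|_\cH\qquad\text{for }s\geq t/2 .
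$$
With a constant $C$ independent of $M$, this gives
$$
\|\e^{-tL}u\|_\cH^2\leq\e^{CM/t}\int_0^t\|\e^{-sL}u\|_\omega^2\dd s+\e^{(CM-M^2)/t}\|u\|_\cH^2 .
$$
Take $M\geq2C$ and $\beta=CM$. Then
\begin{equation}\label{step}
\e^{-\beta/t}\|\e^{-tL}u\|_\cH^2-\e^{-2\beta/t}\|u\|_\cH^2\leq\int_0^t\|\e^{-sL}u\|_\omega^2\dd s .
\end{equation}

Let $T\leq1$ and $T_j=2^{-j}T$. We apply \eqref{step} to $\e^{-T_{j+1}L}u$ with $t=T_{j+1}$. Setting $m_j=\e^{-2\beta/T_j}\|\e^{-T_jL}u\|_\cH^2$, we get
$$
m_j-m_{j+1}\leq\int_{T_{j+1}}^{T_j}\|\e^{-sL}u\|_\omega^2\dd s .
$$
Since $m_j\to0$, summation over $j\geq0$ gives
$$
\|\e^{-TL}u\|_\cH^2\leq\e^{2\beta/T}\int_0^T\|\e^{-sL}u\|_\omega^2\dd s .
$$
The adjoint of $f\mapsto P(\mathbf 1_\omega f)$, for the measure $\rho\dd x$, is the restriction to $\omega$. By the duality between final state observability and null controllability \cite[Chapter 11]{TW}, the last inequality proves the theorem for $T\leq1$. For $T>1$ we control on $(0,1)$ and take $f=0$ afterwards.
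\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-decay}]
We are in the Lam\'e case. By \cite{Bu1,BD}, a bounded semigroup on a Hilbert space satisfies $\|\e^{t\cA}\cA^{-k}\|\leq C_k(\log(2+t))^{-k}$ provided that $i\R$ lies in the resolvent set of $\cA$ and
\begin{equation}\label{res}
\|(i\mu-\cA)^{-1}\|\leq C\e^{C|\mu|},\qquad\mu\in\R .
\end{equation}
Since $\cA$ is invertible, it is enough to consider $|\mu|\geq\mu_0>0$. We treat the damping as a perturbation, as in \cite{Bu2}.

Let $B\subset\omega$ be a ball whose closure lies in a phase, and let $\tau=1+|\mu|$. We first show that
\begin{equation}\label{hautus}
\|u\|_\cV\leq\e^{C\tau}\big(\|u\|_B+\|(L-\mu^2)u\|_{\cV'}\big),\qquad u\in\cV .
\end{equation}
For $0<\delta<1$, let $u_1\in\Pi_\tau\cH$ be the spectral projection of $u$ on $[\mu^2-\delta,\mu^2+\delta]$. The spectral theorem gives
$$
\|u-u_1\|_\cV\leq(1+\mu^2/\delta)\|(L-\mu^2)u\|_{\cV'},
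$$
$$
\|\e^{-tL}u_1-\e^{-t\mu^2}u_1\|_\cH\leq\delta\|u_1\|_\cH\qquad(0\leq t\leq1).
$$
By Lemma~\ref{lem-low}, with $B$ in place of $\omega$, we have $\|u_1\|_\cH\leq\e^{C\tau}(\|u_1\|_B+\delta\|u_1\|_\cH)$. Choosing $\delta=\frac12\e^{-C\tau}$ and using $\|u_1\|_\cV\leq\tau\|u_1\|_\cH$, we obtain \eqref{hautus}.

The equation $(i\mu-\cA)(u,v)=(f,g)$ is equivalent to
\begin{equation}\label{helm}
v=i\mu u-f,\qquad(L-\mu^2+i\mu\cB)u=h,\qquad\text{where }h=g+(i\mu+\cB)f .
\end{equation}
Let $u\in\cV$ solve the second equation for some $h\in\cV'$, and put $D=\|a^{1/2}\varepsilon(u)\|_\Omega$. Pairing with $u$ and taking the imaginary part, we get
\begin{equation}\label{diss}
|\mu|D^2\leq\|h\|_{\cV'}\|u\|_\cV .
\end{equation}
The equation also gives $\|(L-\mu^2)u\|_{\cV'}\leq\|h\|_{\cV'}+C|\mu|D$. Testing it with $H_0^1(B)^n$, and using $a\geq a_0$ in $B$, we find
$$
\mu^2\|u\|_{H^{-1}(B)}\leq C(\tau D+\|h\|_{\cV'}).
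$$
By Korn's second inequality and the compactness of $H^1(B)\subset L^2(B)$, we have $\|u\|_B\leq C(\|u\|_{H^{-1}(B)}+\|\varepsilon(u)\|_B)$. Thus $\|u\|_B\leq C(D+\|h\|_{\cV'})$. Inserting these bounds and \eqref{diss} in \eqref{hautus}, we obtain
$$
\|u\|_\cV\leq C\e^{C|\mu|}\big(\|h\|_{\cV'}+\|h\|_{\cV'}^{1/2}\|u\|_\cV^{1/2}\big),
$$
and hence $\|u\|_\cV\leq C\e^{C|\mu|}\|h\|_{\cV'}$.

In particular $L-\mu^2+i\mu\cB:\cV\to\cV'$ is injective. It is a compact perturbation of $L+i\mu\cB$, which is an isomorphism by the Lax--Milgram theorem, so it is bijective. Going back to \eqref{helm}, we conclude that $i\mu$ belongs to the resolvent set of $\cA$ and that \eqref{res} holds.
\end{proof}

\end{document}
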